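\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ass}[equation]{Assumption}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\St}{\mathsf{S}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\DIFF}{\mathrm{DIFF}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\Wh}{\mathbf{Wh}}
\newcommand{\CE}{\operatorname{CE}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\Map}{\operatorname{Map}}
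\newcommand{\Sm}{\operatorname{Sm}}
\newcommand{\fib}{\operatorname{fib}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Convergence of orthogonal calculus]{On the convergence of orthogonal calculus for automorphisms of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Taylor towers of orthogonal calculus converge for the smooth and topological pseudoisotopy spaces and for the diffeomorphism and homeomorphism groups of every compact smooth manifold of dimension $d\ge 9$, and for $B\TOP(d)$. The $r$-th approximation to the pseudoisotopy space is $(r+1)(d-6)$-connected. The results are integral and hold for all fundamental groups. Thus surgery theory and $A$--theory begin a sequence of stable theories which together describe automorphism groups of manifolds in all degrees.
\end{abstract}

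\maketitle

\section{Introduction}

This paper studies automorphism groups of manifolds in the degrees which algebraic $K$--theory does not reach. Let $M$ be a compact manifold and let $V$ be a finite-dimensional inner product space with unit disc $D(V)$. We write $C^{\CAT}(M)$ for the space of pseudoisotopies. We write $\CAT^b(M\times V)$ for the group of automorphisms which fix $\partial M\times V$ and move the $V$-coordinate by a bounded amount. If $F$ is a functor of $V$, then $T_rF$ denotes its $r$-th Taylor approximation in the orthogonal calculus of Weiss~\cite{We95}.

\begin{theorem}[Main result]\label{main}
Let $M$ be a compact smooth manifold of dimension $d\ge 9$, and let $\CAT$ be $\DIFF$ or $\TOP$.
\begin{enumerate}
\item For $F(V)=C^{\CAT}(M\times D(V))$ and $r\ge 0$, the map $C^{\CAT}(M)\to T_rF(0)$ is $(r+1)(d-6)$-connected.
\item For $F(V)=B\CAT^b(M\times V)$ and $r\ge1$, the homotopy fiber of $B\CAT(M)\to T_rF(0)$ is $r(d-6)$-connected.
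\item For $F(V)=B\TOP(\RR^d\oplus V)$ and $r\ge 1$, the homotopy fiber of $B\TOP(d)\to T_rF(0)$ is $\bigl((r+1)(d-6)+7\bigr)$-connected.
\end{enumerate}
In particular these towers converge: the map $F(0)\to\holim_r T_rF(0)$ is a weak equivalence in case (1), and a weak equivalence onto the base point component in cases (2) and (3).
\end{theorem}

The fiber of $T_kF(0)\to T_{k-1}F(0)$ is $\Omega^\infty((\Theta_k)_{hO(k)})$ for a spectrum $\Theta_k$ with $O(k)$-action. In case (1), the bottom of the tower is the stable pseudoisotopy space, which is determined by $A$--theory~\cite{WJR}. In case (2), the bottom is accessible to surgery theory, and $\Theta_1$ is the desuspended Whitehead spectrum~\cite{WW88}. The higher stages were introduced in order to continue this description, see~\cite{We95,WW01}. They depend only on the values of $F$ on spaces of large dimension, so it is not clear a priori how much they say about $M$. By Theorem~\ref{main}, every homotopy group of $\DIFF(M)$ and $\TOP(M)$ is computed by a finite stage.

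The integral result available so far is Igusa's stability theorem~\cite{Ig}, which gives the connectivity $\min\{(d-7)/2,(d-4)/3\}$ in (1) for $r=0$. Rationally, the exact range for $r=0$ is $d-4$ for high-dimensional simply connected spin manifolds~\cite{KRW,GKK}, and spin manifolds with infinite cyclic fundamental group are treated in~\cite{LM}. For even-dimensional discs there are results at large primes~\cite{Kr}. Krannich and Randal-Williams~\cite{KRW} compute $\Theta_2$ rationally in case (3), and describe $B\TOP(d)$ rationally up to degree about $5d/2$. We are not aware of an earlier convergence theorem for any of these towers in high dimensions.

For aspherical manifolds, the first two stages in (2) are the subject of the Farrell--Jones Conjectures. Enkelmann, L\"uck, Pieper, Ullmann and Winges~\cite{ELPUW} proved the $A$--theoretic conjecture for hyperbolic groups, among others, and deduced a formula for $\pi_n\TOP(M)$ in Igusa's range. In Section~\ref{sec:asph} we extend their description to all degrees. Let $G(M)$ be the monoid of self homotopy equivalences.

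\begin{theorem}\label{asph}
Let $M$ be a smoothable aspherical closed manifold of dimension $d\ge10$ with hyperbolic fundamental group $\pi$. Then $G(M)/\TOP(M)$ is the homotopy limit of a tower of fibrations over a point with fibers $\Omega^\infty((\Theta_k)_{hO(k)})$, $k\ge1$. Here $\Theta_k$ is $(k-1)(d-6)$-connected, and
\[
\Theta_1\simeq\Sigma^{-1}\bigvee_C\Wh^{\TOP}(BC),
\]
with one summand for each conjugacy class of maximal infinite cyclic subgroups $C\subseteq\pi$. In particular, for $1\le n\le d-7$,
\[
\pi_n\TOP(M)\cong\pi_{n+2}\Bigl(E\ZZ/2_+\wedge_{\ZZ/2}\bigvee_C\Wh^{\TOP}(BC)\Bigr).
\]
\end{theorem}

\begin{rem}
We do not identify the spectra $\Theta_k$ beyond those given by $A$--theory, and we do not treat non-smoothable manifolds. The constant $6$ is not claimed to be optimal. By~\cite{KRW} it cannot be lowered below $4$ in (1).
\end{rem}

Section~\ref{sec:tower} formulates a connectivity estimate for the derivatives of smooth pseudoisotopy spaces, and Section~\ref{sec:rel} deduces Theorem~\ref{main} from it. The estimate is proved by induction on the order of the derivative. In Section~\ref{sec:inh} we show that the first homotopy group violating it would be functorial for maps of stable tangent bundles. In Section~\ref{sec:proof} we use this to detect that group in the homology of a moduli space of $2$-handlebodies modulo handle attachments. Section~\ref{sec:trade} shows that this space does not depend on the dimension, so that its derivatives vanish.

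Several ideas have predecessors. Handlebodies were used to study pseudoisotopies by Waldhausen~\cite{Wa}, Krannich~\cite{Kr} and Krannich--Randal-Williams~\cite{KRW}. Our spaces of marked handles are modelled on those of Madsen--Weiss~\cite{MW}. Surgery along contractible spaces of data is the method of Galatius--Randal-Williams~\cite{GRW}, adapted to manifolds with free boundary in~\cite{BP,LF}. Here it is continued past the middle dimension to codimension three, using the disjunction theorems of Goodwillie and Goodwillie--Klein. Section~\ref{sec:inh} is related to the delooping trick of~\cite{BLR} and to the tangential invariance results of~\cite{GKK,KK}. For the orthogonal calculus of $BO(V)$ and of embedding spaces, see Arone~\cite{Ar02,Ar09}.

\section{The orthogonal tower}\label{sec:tower}

Fibers, limits and colimits are meant in the homotopical sense. A pointed space or a spectrum is \emph{$c$-connective} if $\pi_i$ vanishes for $i<c$. We always write $v=\dim V$.

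\subsection{Derivatives}

Let $\cJ$ be the topological category of finite-dimensional real inner product spaces and linear isometric embeddings. For a continuous functor $F$ from $\cJ$ to pointed spaces or to spectra, put $F^{(0)}=F$ and
\begin{gather*}
\tau_{r-1}F(V)=\holim_{0\ne U\subseteq\RR^r}F(V\oplus U),\\
F^{(r)}=\fib(F\to\tau_{r-1}F),\qquad T_{r-1}F=\hocolim_k\tau_{r-1}^kF.
\end{gather*}
The functor $T_0F$ is constant, and $F$ is \emph{reduced} if $T_0F\simeq *$. We use the following facts from~\cite{We95} and its erratum; see also~\cite{BO} for spectra. There are fiber sequences
\begin{equation}\label{weiss}
F^{(r+1)}(V)\to F^{(r)}(V)\to\Omega^rF^{(r)}(V\oplus\RR).
\end{equation}
Derivatives commute with limits and filtered colimits, and for spectra with all colimits. The space $F^{(r)}(0)$ is the derived space of natural transformations from $V\mapsto S^{rV}$ to $F$. For spectra, the fiber of $T_kF\to T_{k-1}F$ has the form $V\mapsto(S^{kV}\wedge\Theta)_{hO(k)}$, and the derivatives of order $>k$ of any such functor vanish. Finally, if $F(V)$ is $(rv+a)$-connective for all $V$, then so is $\tau_{r-1}F(V)$.

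\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item If $F(V)$ is $(rv+a)$-connective for all $V$, then so is $F^{(i)}(V)$ for $i\le r$.
\item If $F^{(r)}(V)$ is $(rv+a)$-connective for all $V$, then so is the fiber of $F(V)\to T_{r-1}F(V)$. Moreover, $F^{(r+1)}(V)$ is $(rv+a-1)$-connective.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) and the last assertion follow from~\eqref{weiss}. For the remaining one, the fiber of $\tau_{r-1}^kF\to\tau_{r-1}^{k+1}F$ is $\tau_{r-1}^kF^{(r)}$, which is $(rv+a)$-connective.
\end{proof}

\begin{dfn}
Fix an integer $\rho\ge1$, the \emph{slope}. A functor $F$ has property $\St_r(a)$ if $F^{(i)}(V)$ is $(i(v+\rho)+a)$-connective for all $V$ and $1\le i\le r$. We abbreviate $\St_r(1)$ to $\St_r$.
\end{dfn}

\begin{rem}\label{twothree}
Let $F'\to F\to F''$ be a fiber sequence. If $F'$ and $F''$ have $\St_r(a)$, so does $F$. If $F'$ and $F$ have $\St_r$ and the first derivative of $F''$ is connected, then $F''$ has $\St_r$. Indeed, the long exact sequence applies in positive degrees, and Lemma~\ref{basic}(2) takes care of $\pi_0$ inductively.
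\end{rem}

\subsection{Homotopy and homology}

\begin{lemma}\label{smash}
Let $r\ge2$, and let $E$ and $E'$ be reduced functors to spectra with $\St_{r-1}(a)$ and $\St_{r-1}(a')$. Then $E\wedge E'$ has $\St_r(a+a')$.
\end{lemma}
\begin{proof}
By Lemma~\ref{basic}(2), the Taylor tower presents $E$ as an iterated extension of functors $E_1,\dots,E_{r-1}$, where $E_k(V)$ is $(k(v+\rho)+a)$-connective, and $E_k$ has the form $(S^{kV}\wedge\Theta)_{hO(k)}$ for $k\le r-2$. Do the same for $E'$. The functor $E_k\wedge E'_m$ is $((k+m)(v+\rho)+a+a')$-connective. Its derivatives of order $\le k+m$ therefore satisfy the estimate, by Lemma~\ref{basic}(1). If $k+m<r$, then $k,m\le r-2$, so it has the form $(S^{(k+m)V}\wedge\Theta)_{hO(k+m)}$ and its remaining derivatives vanish.
\end{proof}

\begin{lemma}\label{hur}
Let $F$ be a reduced functor to simply connected pointed spaces, and let $r\ge1$.
\begin{enumerate}
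\item $F$ has $\St_r$ if and only if $\Sigma^\infty F$ has $\St_r$.
\item Suppose that $F$ has $\St_{r-1}$ and that $F^{(r)}(0)$ is $l$-connective, where $1\le l\le r\rho$. Then $(\Sigma^\infty F)^{(r)}(0)$ is $l$-connective, and $\pi_lF^{(r)}(0)\to\pi_l(\Sigma^\infty F)^{(r)}(0)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
For a reduced functor, $\St_1$ means that its values are $(v+\rho+1)$-connective. So for $r=1$ the assertions are the absolute and the relative Hurewicz theorem.

Let $r\ge2$. By induction, each of the hypotheses implies that both $F$ and $\Sigma^\infty F$ have $\St_{r-1}$. Apply the Goodwillie tower of the identity~\cite{Go03,Jo}. It presents the fiber of $F\to\Omega^\infty\Sigma^\infty F$ as an iterated extension of the functors
\[
\Omega^\infty\bigl((\partial_k\wedge(\Sigma^\infty F)^{\wedge k})_{h\Sigma_k}\bigr),\qquad 2\le k\le r,
\]
and of a remainder which is $((r+1)(v+\rho)+1)$-connective. The spectrum $\partial_k$ is $(1-k)$-connective, and $(\Sigma^\infty F)^{\wedge k}$ has $\St_r(k)$ by Lemma~\ref{smash}. Hence the fiber has $\St_r$. Both $F^{(r)}(V)$ and $(\Sigma^\infty F)^{(r)}(V)$ are $1$-connective by Lemma~\ref{basic}(2). So their homotopy groups agree up to degree $r(v+\rho)$.
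\end{proof}

For a functor $Y$ to unpointed spaces and $y\in Y(0)$, let $Y_y$ be the fiber of $Y\to T_0Y$ at $y$. It is reduced and has the same derivatives of positive order as $(Y,y)$. Put
\[
\Delta_r(Y)=(\Sigma^\infty_+Y)^{(r)}(0).
\]
This spectrum commutes with colimits in $Y$.

\begin{cor}\label{unred}
Suppose that $Y(V)\to T_0Y$ is $2$-connected for all $V$. Suppose that each $Y_y$ has $\St_{r-1}$ and that $Y_y^{(r)}(0)$ is $l$-connective, where $1\le l\le r\rho$. Then $\Delta_r(Y)$ is $l$-connective, and
\[
\pi_l\Delta_r(Y)\cong H_0\bigl(Y(0);\,y\mapsto\pi_lY_y^{(r)}(0)\bigr).
\]
\end{cor}
\begin{proof}
The functor $Y$ is the colimit of its fibers over $T_0Y$, and $T_0Y$ has the same fundamental groupoid as $Y(0)$. Apply Lemma~\ref{hur}(2) to the fibers.
\end{proof}

\subsection{Stabilization of manifolds}\label{sec:stab}

We consider manifolds $W$ whose boundary is the union of a \emph{fixed part} $P$ and a \emph{free part} $\partial_fW$, meeting in a corner along $\partial P$. Choose a function $f\ge0$ on $W$ which vanishes exactly on $\partial_fW$ and is regular there. For $U\in\cJ$ put
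\[
W\otimes U=\{(w,u)\in W\times U\mid |u|^2\le f(w)\},
\]
with fixed part $P\otimes U$ and function $f-|u|^2$. This is $W\times D(U)$ with rounded corners. The construction is strictly associative, and it commutes with gluing along fixed parts. The choice of $f$ is convex, and we include it in the data when we form moduli spaces. An automorphism $\varphi$ of $W$ which preserves the two parts induces the automorphism
\[
(w,u)\mapsto\bigl(\varphi(w),\sqrt{f(\varphi(w))/f(w)}\,u\bigr)
\]
of $W\otimes U$. This is associative as well, and makes sense for homeomorphisms.

We need the following consequence of general position. Suppose that $\dim W\ge2k+2$ and that $W$ is built from a collar on $P_0\otimes\RR$ by handles of index $\le k$. Then $W$ \emph{compresses}: we have $W\cong N\otimes\RR$, where $N$ is built from a collar on $P_0$ by handles of the same indices. Indeed, the free boundary of $N'\otimes\RR$ is the double of $N'$, and the next framed attaching sphere can be moved into the middle of this double.

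Let $\HH(V)=[0,\infty)\otimes V$, where $0$ is a free boundary point. The coordinate $\sqrt{t-|x|^2}$ identifies it topologically with the half-space $V\times[0,\infty)$. In these coordinates, stabilization by $U$ is \emph{rotation}: an automorphism of $M\times\HH(V)$ acts on $M\times V\times\ell$ for each ray $\ell$ from the origin in $U\times[0,\infty)$.

Let $C^{\CAT}(M;V)$ be the group of automorphisms of $M\times\HH(V)$ supported in the product of the interior of $M$ with the unit half-ball. This is our model for the functor $C^{\CAT}(M\times D(V))$. For $U=\RR$ its structure map is the usual stabilization, see~\cite[Section~2.2]{GKK}. We write $C=C^{\DIFF}$. The inclusion $C(M;V\oplus U)\to C(M\times D(V);U)$ is an equivalence, natural in $U$. By Igusa's theorem~\cite{Ig},
\begin{equation}\label{igusa}
BC(M;V)\to BC(M;V\oplus\RR)\quad\text{is $2$-connected if $\dim M\ge9$.}
\end{equation}

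\begin{theorem}[The estimate]\label{est}
If $M$ is a compact smooth manifold of dimension $d\ge9$, then $BC(M;-)$ has $\St_r$ with slope $d-6$ for every $r$.
\end{theorem}

From now on $\rho=d-6$, unless another slope is specified.

\section{Relations between the towers of the various functors}\label{sec:rel}

In this section we deduce Theorem~\ref{main} from Theorem~\ref{est}. For a functor $F$ to pointed spaces, put $\Lambda F(V)=\Omega^VF^{(1)}(V)$.

\begin{lemma}\label{lambda}
The construction $\Lambda$ is right adjoint to the objectwise smash product with $V\mapsto S^V$, and $(\Lambda F)^{(r)}(V)\simeq\Omega^VF^{(r+1)}(V)$.
\end{lemma}
\begin{proof}
The space $F^{(1)}(V)$ is corepresented by the cofiber of $\cJ(V\oplus\RR,U)_+\to\cJ(V,U)_+$, viewed as a functor of $U$. This cofiber is the Thom space of the bundle of orthogonal complements. Its smash product with $S^V$ is $\cJ(V,U)_+\wedge S^U$, which proves the first claim. So transformations from $S^{rU}$ to $\Lambda F$ are transformations from $S^{(r+1)U}$ to $F$. This is the second claim for $V=0$. For general $V$, apply it to $F(V\oplus-)$.
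\end{proof}

Let $\Sm(M\times V)$ be the space of smoothings which are standard near $\partial M\times V$. Let $\Sm_c(M;V)$ be the space of smoothings of $M\times\HH(V)$ with the support condition used for $C(M;V)$. Families of smoothings and of bounded automorphisms are continuous in the weak sense, and compact families of bounded automorphisms are uniformly bounded.

\begin{prop}\label{scan}
There are equivalences of functors
\[
C^{\CAT}(M;-)\simeq\Lambda\,\CAT^b(M\times-),\qquad \Sm_c(M;-)\simeq\Lambda\Sm(M\times-).
\]
\end{prop}
\begin{proof}
The objectwise equivalences are classical, and the point is their naturality. Let $Z(V)$ be $\CAT^b(M\times V)$ or $\Sm(M\times V)$. Let $\widetilde Z(V)$ be the corresponding space for $M\times\HH(V)$, with no condition on the free boundary. It is a functor by rotation. The rotation of a product with $[0,\infty)$ is again a product, so we get a natural transformation $Z\to\widetilde Z$. This is an equivalence, because restriction to the boundary is a left inverse whose fiber is contracted by pushing everything to infinity.

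Let $Z_c(V)\subseteq\widetilde Z(V)$ be $C^{\CAT}(M;V)$ or $\Sm_c(M;V)$. Translation by vectors of $V$ commutes with rotation. It defines a natural map $S^V\wedge Z_c(V)\to\widetilde Z(V)$, whose adjoint is a transformation $Z_c\to\Lambda\widetilde Z\simeq\Lambda Z$.

To identify it at a given $V$, we may assume that $\varphi\in Z_c(V)$ is the product of its boundary value $\varphi_0$ with an interval near the free boundary. Lengthening this collar joins $\varphi$ to the product of $\varphi_0$ with $[0,\infty)$. For $-\infty\le a\le b\le\infty$, let $\varphi_{a,b}\in Z(V\oplus\RR)$ be the product of $\varphi_0$ with $[a,b]$, continued by a copy of $\varphi$ to the right of $b$ and by a mirror copy to the left of $a$. Lengthening by $b$, rotating and restricting to the boundary gives $\varphi_{-b,b}$. Thus $\varphi$ is sent to the $V$-translates of the following point of $Z^{(1)}(V)$: the element $\varphi_0$, together with the path $\varphi_{a,b}$ as $(a,b)$ runs from $(-\infty,\infty)$ through $(0,0)$ to $(\infty,\infty)$.

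Deform this path to the one along which $b=\infty$. In the first case the resulting map is the Alexander trick equivalence of~\cite[Section~1]{WW88}. In the second case it is the classifying map of smoothing theory, which is an equivalence~\cite{BL}, \cite[Essay~V]{KS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{est}]
(3) Put $Z(V)=\TOP(\RR^d\oplus V)/O(\RR^d\oplus V)$. By~\cite[Essay~V]{KS}, $Z^{(1)}(V)$ is $(d+v+1)$-connective, and $\Sm(M\times V)$ is naturally the space of sections over $(M,\partial M)$ of a bundle with fiber $Z(V)$. So $\Sm_c(M;V)$ is connected, and we have a fiber sequence
\begin{equation}\label{smooth}
\Sm_c(M;V)\to BC(M;V)\to BC^{\TOP}(M;V).
\end{equation}
For $M=D^d$ the base is contractible by the Alexander trick. Lemma~\ref{lambda} and Proposition~\ref{scan} now give $\Omega^{d+v}Z^{(r+1)}(V)\simeq BC(D^d;-)^{(r)}(V)$. We conclude by induction on $r$ that
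\begin{equation}\label{topo}
Z^{(r+1)}(V)\quad\text{is $\bigl(d+v+1+r(v+\rho)\bigr)$-connective.}
\end{equation}
Here Lemma~\ref{basic}(2) shows that no homotopy groups are lost by looping. The number in~\eqref{topo} equals $(r+1)(v+\rho)+7$.

The fiber of $BO(\RR^d\oplus V)\to BO$ is a filtered colimit of iterated extensions of the spheres $S^{\RR^{d+i}\oplus V}$, $i\ge0$. By Lemma~\ref{hur}(1) it has $\St_r$ with slope $d-1$ for all $r$. Consider the fiber sequence $Z\to BO(\RR^d\oplus-)\to F$. The space $F^{(1)}(V)=\TOP(d+v+1)/\TOP(d+v)$ is connected. Arguing as in Remark~\ref{twothree}, we find that $F^{(r+1)}(V)$ is $((r+1)(v+\rho)+8)$-connective for $r\ge1$. Now apply Lemma~\ref{basic}(2).

(1) By~\eqref{topo} and obstruction theory, $\Sm_c(M;-)$ has $\St_r$ for all $r$. The stabilization of $BC^{\TOP}(M;V)$ is surjective on $\pi_1$ by~\eqref{smooth} and~\eqref{igusa}. So $BC^{\TOP}(M;-)$ has $\St_r$ for all $r$ by Remark~\ref{twothree}. In both categories, apply Lemma~\ref{basic}(2) and take loop spaces.

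(2) We have $\Omega^{v+1}F^{(r+1)}(V)\simeq C^{\CAT}(M;-)^{(r)}(V)$, which is $r(v+\rho)$-connective for $r\ge1$. It remains to treat the degrees $\le v$. The space $F^{(1)}(V)$ is a union of components of the space of bounded $h$-cobordisms on $M\times V$. In degrees $\le v$ the homotopy groups of the latter are Whitehead groups and lower $K$--groups. Accordingly, $F^{(1)}(V)\to\Omega F^{(1)}(V\oplus\RR)$ is injective on $\pi_0$ and bijective in degrees $1,\dots,v$; see~\cite{AH} and~\cite[Sections~1 and~5]{WW88}. It is surjective in degree $v+1$ by (1). So $F^{(2)}(V)$ is $(v+1)$-connective. By induction and Lemma~\ref{basic}(2), $F^{(r+1)}(V)$ is $(v+1+r(v+\rho))$-connective for $r\ge1$. The same lemma gives the assertion.
\end{proof}

\section{An application to aspherical closed manifolds}\label{sec:asph}

\begin{proof}[Proof of Theorem~\ref{asph}]
Let $F(V)=B\TOP^b(M\times V)$. The Whitehead group and the lower $K$--groups of $\pi$ vanish by the Farrell--Jones Conjecture. So $T_0F$ is the classifying space of the group of block homeomorphisms~\cite{WW88}, \cite[Section~1.4]{WW01}. This is $BG(M)$ by~\cite[Corollary~4.4]{ELPUW}. In particular the fiber of $F(0)\to T_0F$ is $G(M)/\TOP(M)$, and it is connected.

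Consider the tower of fibers of $T_kF(0)\to T_0F$. We have $\Theta_1\simeq\Sigma^{-1}\Wh^{\TOP}(M)$ by~\cite{WW88,WJR}. This spectrum is $0$-connected, and it has the stated form by~\cite[Theorem~1.3]{ELPUW}. For $k\ge2$, the $kv$-th space of $\Theta_k$ is $F^{(k)}(V)$. So $\Theta_k$ is $(k-1)\rho$-connected by the proof of Theorem~\ref{main}(2). Hence all stages of the tower are connected, and it converges by that theorem. The last assertion follows because $G(M)$ is homotopy discrete, as $\pi$ has trivial center.
\end{proof}

\section{Inheritance under handle attachments}\label{sec:inh}

All manifolds are smooth from now on.

\subsection{Multiple disjunction and hypercovers}

Let $W$ be a cobordism from $P$ which is the product $\partial P\times I$ along its side, and let $D\subseteq P$ be a compact neat submanifold. We write $\CE(D;W)$ for the space of neat embeddings $D\times I\to W$ which are standard near $D\times0\cup\partial D\times I$ and send $D\times1$ to the other end of $W$. For $W=P\times I$ these are the concordance embeddings.

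\begin{theorem}\label{disj}
Let $N$ be a manifold of dimension $m\ge4$. Let $Q_1,\dots,Q_s$ be disjoint compact submanifolds transverse to $\partial N$, with handle dimensions $q_i$ relative to $Q_i\cap\partial N$. Put $Q_S=\bigcup_{i\in S}Q_i$ and $\Sigma=\sum_i(m-q_i-2)$.
\begin{enumerate}
\item \textup{(Goodwillie~\cite[Theorem~D]{Go90}; Hudson~\cite{Hu}.)} Let $D$ be a compact neat $p$-dimensional submanifold disjoint from the $Q_i$, and suppose that $p,q_i\le m-3$. Then the cube $S\mapsto\CE(D;(N\setminus Q_S)\times I)$ is $(m-p-2+\Sigma)$-cartesian, and its terms are connected.
\item \textup{(Goodwillie--Klein~\cite[Theorem~A]{GK}.)} Let $s\ge1$. Let $D$ be a compact manifold with a fixed embedding of part of its boundary into $\partial N$, disjoint from the $Q_i$. If $D$ has handle dimension $p$ relative to that part, then the cube $S\mapsto\Emb(D,N\setminus Q_S)$ is $(1-p+\Sigma)$-cartesian.
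\end{enumerate}
\end{theorem}

Let $Z$ be a contravariant functor from fin(i.e.\ finite) subsets of $\NN$ to spaces with $Z(\emptyset)\simeq*$. We call $Z$ a \emph{hypercover} if all its matching maps $Z(T)\to\holim_{S\subsetneq T}Z(S)$ are surjective on $\pi_0$.

\begin{lemma}\label{hyper}
\leavevmode
\begin{enumerate}
\item If $Z$ is a hypercover, then $\hocolim_{T\ne\emptyset}Z(T)$ is contractible.
\item Suppose that for all $|T|\ge2$ the map $Z(T)\to\prod_{t\in T}Z(\{t\})$ is surjective on $\pi_0$, and that the total fiber of the cube $(Z(S))_{S\subseteq T}$ at each point of $Z(T)$ is connected. Then the matching maps for $|T|\ge2$ are $1$-connected.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Replace $Z$ by a Reedy fibrant diagram of simplicial sets with $Z(\emptyset)=*$. The matching maps become surjective in every simplicial degree. So it suffices to treat a diagram of sets. Its homotopy colimit is a complex with a simplex $\Delta^T$ for each element of $Z(T)$. Given a finite subcomplex, choose a vertex in $Z(\{t\})$ for an index $t$ which it does not use. Surjectivity of the matching maps lets us cone off the subcomplex to this vertex, one simplex at a time.

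(2) The map $\holim_{S\subsetneq T}Z(S)\to\prod_tZ(\{t\})$ is a composite of base changes of matching maps for $2\le|S|<|T|$. By induction it is $1$-connected. So the matching map for $T$ is surjective on $\pi_0$, and its fibers are the given total fibers.
\end{proof}

\subsection{The first obstruction group}\label{sec:obs}

We prove Theorem~\ref{est} by induction on $r$, for all manifolds of all dimensions $\ge9$ at once. Since $C(N;V\oplus-)\simeq C(N\times D(V);-)$, it suffices to estimate the $r$-th derivative at $V=0$. We will derive a contradiction from the following assumption, which is in force until the end of Section~\ref{sec:proof}.

\begin{ass}\label{assume}
We are given $d\ge9$, $r\ge1$ and $l\le r\rho$. For every compact $d$-manifold $N$, the functor $BC(N;-)$ has $\St_{r-1}$, and its $r$-th derivative at $0$ is $l$-connective. For some $N$, the group
\[
o(N)=\pi_l\bigl(BC(N;-)^{(r)}(0)\bigr)
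\]
is nontrivial.
\end{ass}

We have $l\ge2$, by~\eqref{igusa} if $r=1$ and by Lemma~\ref{basic}(2) otherwise. So $o$ is a functor to abelian groups on isotopy classes of embeddings of $d$-manifolds. A \emph{$k$-skeleton} $N_k\subseteq N$ is the union of the handles of index $\le k$ in a handle decomposition ordered by index.

\begin{prop}\label{skel}
The map $o(N_2)\to o(N)$ is surjective, and $o(N_3)\to o(N)$ is bijective.
\end{prop}
\begin{proof}
For a compact submanifold $N'\subseteq N$ of codimension zero put
\[
Z_{N'}=\fib\bigl(BC(N';-)\to T_0BC(N;-)\bigr),\qquad E(N')=\Delta_r(Z_{N'}).
\]
By Corollary~\ref{unred}, $E(N')$ is $l$-connective and $\pi_lE(N')=H_0(Z_{N'}(0);o(N'))$. In particular $\pi_lE(N)=o(N)$.

We claim that if $N''\subseteq N$ is obtained from $N'$ by attaching a handle of index $i\ge2$, then the cofiber of $E(N')\to E(N'')$ is $(l+i-2)$-connective. This is clear for $i=2$. For $i\ge3$, choose disjoint parallel copies $Q_t$, $t\in\NN$, of the cocore, with disjoint tubular neighborhoods. Let $N^T$ be the complement of the neighborhoods with $t\in T$. The fiber of $BC(N^T;V)\to BC(N'';V)$ is the space of concordance embeddings of $Q_T\times D(V)$ in $N''\times D(V)$. These fibers form a hypercover by Theorem~\ref{disj}(1) and isotopy extension. Hence
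\[
\hocolim_{T\ne\emptyset}BC(N^T;V)\simeq BC(N'';V),
\qquad
\hocolim_{T\ne\emptyset}E(N^T)\simeq E(N'').
\]
Let $c(T)$ be the cofiber of $E(N')\to E(N^T)$. The manifold $N^T$ is obtained from $N'$ by attaching $|T|-1$ handles of index $i-1$. So $c(T)$ is trivial for $|T|=1$, and it is $(l+i-3)$-connective in general by induction. The cofiber in the claim is filtered with quotients $\bigvee_{|T|=k+1}\Sigma^kc(T)$. This proves the claim.

Thus $\pi_lE(N_2)\to o(N)$ is surjective and $\pi_lE(N_3)\to o(N)$ is bijective. By Hudson's theorem, attaching handles of index $\ge3$ induces a surjection on $\pi_0C$. So $Z_{N_2}(0)$ and $Z_{N_3}(0)$ are connected. Finally, $N_2$ and $N_3$ compress, so each is a product with an interval. Juxtaposition along this interval makes $BC(N_k;-)$ a functor to $H$-spaces for $k=2,3$. The coefficient systems are therefore constant, and $\pi_lE(N_k)=o(N_k)$.
\end{proof}

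\begin{cor}\label{retr}
Fix a compact $d$-manifold $M$. Every bundle map $TN\oplus\RR\to TM\oplus\RR$ determines a homomorphism $\varepsilon_N\colon o(N)\to o(M)$, which depends only on its homotopy class. These homomorphisms are compatible with codimension zero embeddings $N\to N'$, and the identity of $TM\oplus\RR$ gives the identity.
\end{cor}
\begin{proof}
Over $N_3$ the bundle map destabilizes, uniquely up to homotopy. By immersion theory and general position it determines a unique isotopy class of embeddings $N_3\to M$, as $d\ge8$. Let $\varepsilon_N$ be the composite $o(N)\cong o(N_3)\to o(M)$. If $N\subseteq N'$, then $N_3$ can be isotoped into $N'_3$. So uniqueness gives compatibility, and also independence of the skeleton.
\end{proof}

\section{Proof of the estimate for smooth pseudoisotopies}\label{sec:proof}

\subsection{Moduli spaces modulo handle attachments}

Let $\xi$ be a vector bundle of rank $n\ge10$ over a connected space $B$. A $\xi$-structure on an $n$-manifold is a bundle map from its tangent bundle to $\xi$. Let $\cC_\xi$ be the cobordism category of manifolds with boundary~\cite{Ge}, viewed as a symmetric monoidal $\infty$-category. An object is a compact $(n-1)$-manifold $P$, possibly with boundary, with a bundle map $TP\oplus\RR\to\xi$. A morphism $P'\to P$ is a compact $\xi$-manifold with fixed part $P'\sqcup P$ and arbitrary free part.

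Let $\cM(P)=\cC_\xi(P,\emptyset)$ be the moduli space of compact $\xi$-manifolds with fixed part $P$. It is the disjoint union, over the diffeomorphism types $W$, of the homotopy orbits of $\DIFF(W\text{ rel }P)$ on the space of $\xi$-structures relative to $P$. Gluing a morphism $K\colon P'\to P$ gives $K_*\colon\cM(P)\to\cM(P')$. By Section~\ref{sec:stab}, $-\otimes U$ is a symmetric monoidal functor $\cC_\xi\to\cC_{\xi\oplus U}$, and $V\mapsto\cM(P\otimes V)$ is a functor on $\cJ$.

Let $\cM_j(P)\subseteq\cM(P)$ consist of the manifolds which can be built from a collar on $P$ by handles of index $\le j$. It is a union of components.

Fix a frame of $\xi$ at one point. It gives a $\xi$-structure on the handle $D^i\times D^{n-i}$, whose fixed part is $A_i=S^{i-1}\times D^{n-i}$. We call a copy of $A_i$ in the fixed part of a manifold a \emph{mark of index $i$}. There are two maps
\[
\cM(P\sqcup A_i)\rightrightarrows\cM(P).
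\]
The first \emph{attaches} the handle. The second \emph{forgets} the mark, by gluing $A_i\times I$ with its other end free. Both preserve $\cM_j$ if $i\le j+1$, because the piece glued in is a disc or has handles of index $0$ and $i-1$.

Operations at different marks commute coherently, so they define a semi-cubical diagram of spaces. We choose a strict model for it.

\begin{dfn}
For $k\le\min\{j+1,n\}$, put
\[
X_j^k(P)=\Bigl(\coprod_{a_0,\dots,a_k\ge0}\cM_j(P\sqcup A_0^{\sqcup a_0}\sqcup\dots\sqcup A_k^{\sqcup a_k})\times[0,1]^{a_0+\dots+a_k}\Bigr)\Big/\sim.
\]
Each mark has a coordinate. The relation attaches the handle when the coordinate is $0$, and forgets the mark when it is $1$.
\end{dfn}

Stabilization preserves marks, handles and their indices, so $V\mapsto X_j^k(P\otimes V)$ is a functor on $\cJ$. The next theorem is proved in Section~\ref{sec:trade}, without using Assumption~\ref{assume}.

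\begin{theorem}\label{const}
For every $\xi$ and $P$, the map $X_2^3(P)\to X_2^3(P\otimes\RR)$ is an equivalence.
\end{theorem}

\subsection{Pseudoisotopies and $2$-handlebodies}

Let $n=d+1$, and suppose that $P$ is diffeomorphic to $P_0\otimes\RR$ for some $P_0$. Let $W\in\cM_2(P)$. The group $C(\partial_fW;V)$ acts on $W\otimes V$ through a collar of $\partial_fW$. The space of structures which agree with the given one outside the stabilized collar is contractible. So we obtain a natural transformation
\begin{equation}\label{insert}
BC(\partial_fW;-)\to\cM_2(P\otimes-).
\end{equation}
It varies continuously with $W$ and commutes with gluing along $P$.

By compression, $W=N\otimes\RR$, where $N$ is a $d$-manifold with handles of index $\le2$ relative to $P_0$. Then $\partial_fW$ is the double of $N$ along $\partial_fN$. Let $N_+$ and $N_-$ be its two halves, slightly shrunk.

Let $\cM^+(V)$ be the moduli space of manifolds $W'\in\cM_2(P\otimes V)$ with the following data, all standard along $P_0$:
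\begin{itemize}
\item an embedding $N_+\to\partial_fW'$ such that $N_+\to W'$ is a simple homotopy equivalence;
\item an identification of its normal bundle with $N_+\times V$;
\item a homotopy from the induced structure on $TN_+\oplus\RR\oplus V$ to the one given by $W$.
\end{itemize}
This is a functor of $V$, because $\partial_fW'$ lies in $\partial_f(W'\otimes U)$ with normal bundle $U$.

Since all handles have codimension at least three, the complement of $N_+$ in $\partial_fW'$ has the same fundamental groupoid as $W'$. By duality and the $s$-cobordism theorem, $W'$ is a product cobordism on $(P\otimes V)\cup(N_+\times D(V))$. For $W'=W\otimes V$, the other end is $N_-\times D(V)$ up to a collar. Hence~\eqref{insert}, restricted to $N_-$, lifts to an equivalence $BC(N_-;V)\simeq\cM^+(V)$. We obtain a fiber sequence of functors, based at $W$,
\begin{equation}\label{xi}
\Xi\to BC(N_-;-)\to\cM_2(P\otimes-).
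\end{equation}

Let $Y=\partial_fW'$. By immersion theory, the fiber of $\cM^+(V)\to\cM_2(P\otimes V)$ over $W'$ is a union of components of an iterated extension of the following three spaces, all formed relative to $P_0$:
\begin{enumerate}
\item[(a)] the fiber of $\Emb(N_+,Y)\to\Imm(N_+,Y)$;
\item[(b)] the loop space of the space of sections of a bundle over $N_+$ with fiber $O(\RR^{d+1}\oplus V)/O(\RR^d\oplus V)=S^{\RR^d\oplus V}$;
\item[(c)] the fiber of $\Map(N_+,Y)\to\Map(N_+,B)$.
\end{enumerate}
The term (b) arises because a normally framed immersion gives a bundle map of rank $d+v$, whereas the structure has rank $d+1+v$. This description is natural in $V$.

\begin{lemma}\label{twoconn}
The map $\cM_2(P\otimes V)\to T_0\cM_2(P\otimes-)$ is $2$-connected.
\end{lemma}
\begin{proof}
Every component of the target comes from some $W\in\cM_2(P)$, by compression and obstruction theory. The spaces (a) and (b) are $(d+v-5)$-connective, and $Y\to W'$ is $(d+v-2)$-connected. So the fiber over $W'$ has a $(d+v-5)$-connected map to the space of simple homotopy equivalences $N_+\to W'$ over $B$ and relative to $P_0$. The latter does not change under stabilization. Hence the square formed by $\cM^+(V)\to\cM_2(P\otimes V)$ and its $T_0$ is $(d-5)$-cartesian. The fiber of $\cM^+(V)\to T_0\cM^+$ is simply connected by~\eqref{igusa}, and the assertion follows.
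\end{proof}

\begin{lemma}\label{emb}
The functor $\Xi$ has $\St_s$ for every $s$.
\end{lemma}
\begin{proof}
Put $Y(V)=\partial_f(W\otimes V)$. This manifold has dimension $d+v$, and is obtained from $N\times S^V$ by collapsing the spheres over $\partial_fN$. So the fiber of $Y(V)\to N$ is $J\wedge S^V$, where $J$ is the unreduced suspension of the fiber of $\partial_fN\to N$. The space $J$ is $(d-2)$-connective.

Let $S$ be a finite subset of the interior of $Y(0)$, and let $G(V)$ be the fiber of $Y(V)\setminus S\to N$. Collapsing onto neighborhoods of the points gives a natural cofiber sequence
\[
G(V)\to J\wedge S^V\to\bigvee(\Omega N)_+\wedge S^{\RR^d\oplus V},
\]
with one summand for each point of $S$ over the given component of $N$. So $G(V)$ is simply connected, $\Sigma^\infty G(V)$ is $(v+d-2)$-connective, and the derivatives of $\Sigma^\infty G$ of order $\ge2$ vanish. By Lemma~\ref{hur}(1), the functor $Y(V)\setminus S$ has $\St_s$ with slope $d-3$, for all $s$ and all base points in $Y(0)\setminus S$. The same holds for the ordered configuration spaces of $Y(V)$, which are iterated extensions of such functors. It also holds for $S^{\RR^d\oplus V}$.

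Taking sections over $(N_+,P_0)$ lowers connectivity by at most $2$, and looping lowers it by one more. As $s(v+d-3)-3\ge s(v+\rho)$, the $s$-th derivatives of (b) and (c) are $(s(v+\rho)+1)$-connective.

For (a) we use the embedding calculus tower, whose first stage is the space of immersions. By~\cite[Corollary~2.5]{GW} and~\cite{GK}, the map from $\Emb(N_+,Y(V))$ to the $s$-th stage has $(s(v+d-4)-1)$-connective fiber. This number is at least $s(v+\rho)+1$, so Lemma~\ref{basic}(1) gives the required estimate for the $s$-th derivative of that fiber.

For $2\le k\le s$, the $k$-th layer is a space of sections over the unordered configurations of $k$ points of $N_+$, trivial near the fat diagonal and near $P_0$~\cite[Sections~9 and~10]{We99}. The base has relative cohomological dimension $\le2k$. The fiber is the total fiber of a $k$-cube of ordered configuration spaces of $Y(V)$. So the $s$-th derivative of the layer is $(s(v+d-3)+1-3k)$-connective. This number is again at least $s(v+\rho)+1$.
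\end{proof}

\begin{prop}\label{first}
The spectrum $\Delta_r(\cM_2(P\otimes-))$ is $l$-connective, and the maps~\eqref{insert} induce an isomorphism
\[
H_0\bigl(\cM_2(P);\,W\mapsto o(\partial_fW)\bigr)\cong\pi_l\Delta_r(\cM_2(P\otimes-)).
\]
\end{prop}
\begin{proof}
Base the functor $\cM_2(P\otimes-)$ at $W$. It has $\St_{r-1}$ by~\eqref{xi}, the two lemmas and Remark~\ref{twothree}. Its $r$-th derivative is connected, by Lemma~\ref{twoconn} if $r=1$ and by Lemma~\ref{basic}(2) otherwise. By Lemma~\ref{emb}, its $r$-th derivative at $0$ has the same homotopy groups as that of $BC(N_-;-)$ up to degree $r\rho$. So it is $l$-connective, with $\pi_l\cong o(N_-)$.

This isomorphism factors through $o(N_-)\to o(\partial_fW)$. The latter map is bijective by Proposition~\ref{skel}, since $\partial_fW$ is obtained from $N_-$ by attaching handles of index $\ge d-2$. Now apply Corollary~\ref{unred}.
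\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Theorem~\ref{est}]
Suppose that Assumption~\ref{assume} holds. By Proposition~\ref{skel}, there is a connected $d$-manifold $M$ with handles of index $\le2$ such that $o(M)\ne0$. Take $B=M$ and $\xi=TM\oplus\RR$, and regard $M$ as an object of $\cC_\xi$. The disjoint union of $M$ and any marks of index $\le3$ compresses, so Proposition~\ref{first} applies to it.

Let $X(V)=X_2^3(M\otimes V)$. Then $\Delta_r(X)$ is the realization of a semi-cubical diagram of $l$-connective spectra. So $\pi_l\Delta_r(X)$ is the coequalizer of the attaching and forgetting maps
\[
\bigoplus_{i=0}^3H_0\bigl(\cM_2(M\sqcup A_i);o(\partial_f-)\bigr)\rightrightarrows H_0\bigl(\cM_2(M);o(\partial_f-)\bigr).
\]
Both maps are induced by inclusions of free boundaries.

The $\xi$-structure of $W$ restricts to a bundle map $T\partial_fW\oplus\RR\to TM\oplus\RR$. Corollary~\ref{retr} turns it into a homomorphism $o(\partial_fW)\to o(M)$. These homomorphisms form a map of local systems and are compatible with the two maps above. They therefore define $\pi_l\Delta_r(X)\to o(M)$. This map is surjective, since it is the identity on the contribution of $W=M\times I$.

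By Theorem~\ref{const} the functor $X$ is constant, so $\Delta_r(X)\simeq*$. Hence $o(M)=0$, a contradiction.
\end{proof}

\section{Trading handles: completion of the proof}\label{sec:trade}

It remains to prove Theorem~\ref{const}. When handles of all indices are allowed, the corresponding statement follows from Genauer's theorem. We then remove the handles of index $n,n-1,\dots$ in turn.

We use two elementary facts. Let $W\in\cM_j(P)$ with $j\ge1$.
\begin{itemize}
\item[(F1)] If $R\subseteq\partial_fW$ is a compact submanifold of codimension zero with handles of index $<j$, then $W\in\cM_j(P\sqcup R)$. Indeed, each $i$-handle of $R$ gives an $(i+1)$-handle joining $W$ to a new collar on $R$.
\item[(F2)] The complement of an open ball in $W$ lies in $\cM_j(P\sqcup S^{n-1})$. For $j=n$ there is nothing to prove. For $j<n$ it is the boundary connected sum of $W$ and a collar on $S^{n-1}$.
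\end{itemize}

\subsection{Straightening}

Choosing a collar of $\partial P$ in $\partial_fW$, we view $W$ as a cobordism from $P$ which is a product along its side. A \emph{$j$-spine} is a finite sequence of neat discs of dimension $\le j$ with two properties. First, each disc lies in the cobordism obtained by removing tubular neighborhoods of its predecessors, and has its boundary in the lower end. Second, what remains after removing all of them is a product cobordism. These discs are the extended cores of a handle decomposition, so $W$ has a $j$-spine if and only if $W\in\cM_j(P)$.

An element of $\CE(D;W)$ is \emph{straight} for a spine if it misses the spine and equals $D\times I$ in some product structure on the complement.

\begin{lemma}\label{straight}
Let $c\ge3$, $j\le c$ and $W\in\cM_j(P)$. Let $D,D'\subseteq P$ be disjoint compact neat submanifolds of codimension $c$.
\begin{enumerate}
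\item The space $\CE(D;W)$ is nonempty.
\item Let $Q'\in\CE(D';W)$ be straight for a $j$-spine. Then every $Q\in\CE(D;W)$ is isotopic to an embedding which is disjoint from $Q'$ and whose union with $Q'$ is straight for some $j$-spine.
\item Every element of $\CE(D;W)$ is straight for some $j$-spine.
\end{enumerate}
\end{lemma}
\begin{proof}
Attaching spheres have dimension $<c$, so by general position all handles can be attached away from $D$. This gives (1). Part (3) follows from (2) with $D'=\emptyset$ and isotopy extension.

For (2), put $q=n-c=\dim Q$. Suppose first that $q\le2$ and $j=c$. General position makes $Q$ disjoint from $Q'$. Removing both does not change $\pi_0$ or $\pi_1$ of $W$ or of its upper end. So the complement is $(q-1)$-connected relative to its upper end. Its handles of index $>c$ are dual to handles of index $0$ or $1$, and they can be eliminated as in the proof of the $s$-cobordism theorem. This gives the required spine.

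In the other cases we move the given spine off $Q$ by an isotopy supported away from $Q'$. Order the spine by dimension, and make $Q$ transverse to $Q'$. General position takes care of the discs of dimension $<c$, and we remove them from $W$. If any discs remain, then $q\ge3$. We may take them to be disjoint $c$-discs with boundary in the present lower end. Since $c\ge3$, that end has the same fundamental groupoid as the present cobordism.

The discs meet $Q$ in finitely many points. Join such a point to $D$ by an arc in $Q\setminus Q'$, and to the boundary of its disc by an arc in the disc. Choose both arcs to avoid the other intersection points. Together with a suitable arc in the lower end, they bound a triangle. As $c,q\ge3$, general position makes the triangle embedded, with no further intersections with the discs, with $Q$ or with $Q'$. Push the disc across the triangle, letting its boundary slide along the third side and past $D$. There is no framing obstruction, because the framing is prescribed only on the first two sides. This removes the intersection point.

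In the end $Q$ lies in a product cobordism in which $Q'=D'\times I$. By Hudson's theorem, $Q$ is isotopic to $D\times I$.
\end{proof}

\begin{cor}\label{cut}
Let $c\ge3$ and $1\le j\le c$. Suppose that attaching the handles to $W'\in\cM(P\sqcup A_c^{\sqcup a})$ gives an element of $\cM_j(P)$. Then $W'\in\cM_j(P\sqcup A_c^{\sqcup a})$.
\end{cor}
\begin{proof}
Remove a ball about the center of each attached handle, and use (F2). What remains of a cocore is an annulus starting at $S^{n-c-1}\subseteq S^{n-1}$. By Lemma~\ref{straight}(3) these annuli are straight for a $j$-spine. Removing their tubular neighborhoods gives $W'$ with its marks, and the spine survives.
\end{proof}

\subsection{Spaces of discs}

\begin{prop}\label{discs}
Let $c\ge3$ and $W\in\cM_c(P)$.
\begin{enumerate}
\item If $D_t\subseteq P$, $t\in\NN$, are disjoint compact neat submanifolds of codimension $c$, then $T\mapsto\CE(D_T;W)$ is a hypercover.
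\item Let each $H_t$ be a finite disjoint union of copies of $D^c\times D^{n-c}$. Let $Z(T)$ be the space of embeddings of $\coprod_{t\in T}H_t$ in $W\setminus P$ which send exactly the parts $D^c\times S^{n-c-1}$ to $\partial_fW$. Then the matching maps of $Z$ for $|T|\ge2$ are $1$-connected.
\end{enumerate}
\end{prop}
\begin{proof}
We verify the hypotheses of Lemma~\ref{hyper}(2). Put $q=n-c$.

(1) Lemma~\ref{straight} gives nonemptiness and surjectivity on $\pi_0$. Let $Q_0,\dots,Q_s$, $s\ge1$, be disjoint embeddings. By isotopy extension, the total fiber in question is that of the $s$-cube
\[
S\mapsto\CE(D_0;W\setminus Q_S),\qquad S\subseteq\{1,\dots,s\}.
\]
Choose a $c$-spine for which all $Q_i$ are straight. Let $W=W_0\supseteq W_1\supseteq\dots\supseteq W_m$ be obtained by removing its discs one at a time. For the product $W_m$, the total fiber is connected by Theorem~\ref{disj}(1).

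Consider the $(s+1)$-cube $\CE(D_0;W_{a+1}\setminus Q_\bullet)\to\CE(D_0;W_a\setminus Q_\bullet)$. Restriction to $D_0\times1$ maps its source and its target to the same cube of embeddings in the upper end. The fibers are embedding spaces of the $q$-manifold $D_0\times I$ with its whole boundary fixed. They are formed in the complements of $s$ submanifolds of dimension $q$ and one disc of dimension $\le c$. By Theorem~\ref{disj}(2), the $(s+1)$-cube is $k$-cartesian for
\[
k=1-q+s(c-2)+(n-c-2)=s(c-2)-1\ge0.
\]
So the total fiber for $W_{a+1}$ maps onto $\pi_0$ of the total fiber for $W_a$. Hence all these total fibers are connected.

(2) Up to equivalence we can replace $H_t$ by the union $B_t\cup Q_t$ of small balls about the centers and the cocores. Given embeddings of the individual $B_t\cup Q_t$, we can shrink and move the balls so that they miss the other systems. Outside the balls the cocores are annuli as in (1). By (F2) and Lemma~\ref{straight} they can be made disjoint. This gives surjectivity on $\pi_0$.

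Now fix a point of $Z(T)$. Factor each edge of the cube by restricting first from $B_t\cup Q_t$ to $B_t$, and then to $\emptyset$. The total fiber is an iterated extension of the total fibers of the resulting $2^{|T|}$ smaller cubes. If all edges of such a cube are of the first kind, its total fiber is one of those treated in (1), for the complement of the balls. Otherwise take fibers along an edge of the second kind. We obtain a cube of embedding spaces of $B_t$, which has handle dimension $0$, in complements of balls and annuli of handle codimension $\ge3$. This cube is $2$-cartesian by Theorem~\ref{disj}(2). So all the total fibers are connected.
\end{proof}

\subsection{Cutting handles}

\begin{prop}\label{stepone}
For $3\le j\le n$, the inclusion $X_{j-1}^j(P)\to X_j^j(P)$ is an equivalence.
\end{prop}
\begin{proof}
Let $P'$ be the union of $P$ and some marks of index $\le j$. For finite $T\subseteq\NN$, consider elements of $\cM_j$ whose fixed part consists of $P'$ and, for each $t\in T$, an ordered finite block of additional marks of index $j$. Let $Y_T(P')$ consist of those which satisfy the following condition for every $t\in T$: forgetting block $t$ and attaching the handles of the other blocks gives an element of $\cM_{j-1}(P')$. Attaching handles makes $Y_T(P')$ contravariant in $T$, and $Y_\emptyset(P')=\cM_j(P')$. The condition is preserved by attaching or forgetting marks of $P'$.

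Fix $W\in\cM_j(P')$. By isotopy extension and Corollary~\ref{cut}, the fiber of $Y_T(P')$ over $W$ is the space of $T$-tuples of disjoint systems of embedded $j$-handles, with a homotopy from the induced structure on each handle to the standard one, such that removing any one system from $W$ gives an element of $\cM_{j-1}(P')$.

For $|T|=1$ this space is nonempty. Take the $j$-handles of a handle decomposition of $W$. Their structures are homotopic to the standard one after a reflection if necessary, because $B$ is connected. The homotopies and the condition concern each system separately. So for $|T|\ge2$ the matching maps are base changes of those in Proposition~\ref{discs}(2). Thus the fibers form a hypercover.

Let $Y$ be the realization of the $Y_T(P')$, both over nonempty $T$ and in the cubical directions. By Lemma~\ref{hyper}(1), attaching all blocks gives an equivalence of pairs
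\[
p\colon(Y,Y')\to\bigl(X_j^j(P),X_{j-1}^j(P)\bigr),
\]
where $Y'$ is the part lying over the subspaces $\cM_{j-1}(P')$.

A point of $Y$ has barycentric coordinates $(s_t)_{t\in T}$. For $u\in[0,1]$, define $p_u\colon Y\to X_j^j(P)$ as follows. Append the blocks, in order, to the list of marks of index $j$. Give each mark of block $t$ the coordinate $u\,s_t/\max_{t'}s_{t'}$. This respects all face identifications, and $p_0=p$.

By Corollary~\ref{cut}, each $p_u$ maps $Y'$ into $X_{j-1}^j(P)$. For $u=1$ some block is forgotten, so by the same corollary $p_1$ maps all of $Y$ into $X_{j-1}^j(P)$. Hence the relative homotopy groups of the pair vanish.
\end{proof}

\subsection{Cancelling marks}

\begin{lemma}\label{glue}
Let $1\le j\le n$, and let $R$ and $R'$ be objects with handle decompositions of index $<j$. Let $K\colon R'\to R$ be built from a collar on $R'\sqcup R$ by handles of index $\le j$. Then $K$ induces an equivalence $X_j^j(P\sqcup R)\to X_j^j(P\sqcup R')$.
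\end{lemma}
\begin{proof}
Gluing $K$ preserves $\cM_j$, since we can first build $R\times I$ and then attach the handles on both sides.

Suppose that $K'$ is obtained from $K$ by attaching a handle of index $i\le j$. We may assume that the handle has the standard structure. By (F1), gluing $K$ with the attaching region marked gives a map to $X_j^j(P\sqcup R'\sqcup A_i)$. Treat this copy of $A_i$ as the first mark of index $i$, and let its coordinate run from $0$ to $1$. This is a homotopy from $K'_*$ to $K_*$.

So all morphisms $R'\to R$ of the kind considered induce the same map, up to homotopy, as the collar on $R'\sqcup R$. This class of morphisms contains the identities and is closed under composition. Hence the collar in the opposite direction induces a homotopy inverse of $K_*$.
\end{proof}

Let $L$ be the realization of the semi-cubical set with one cube in each dimension. Recording the coordinates of the marks of index $k$ defines a map $X_j^k(P)\to L$.

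\begin{prop}\label{steptwo}
For $3\le j<n$, there is a fiber sequence
\[
X_j^j(P)\to X_j^{j+1}(P)\to L.
\]
\end{prop}
\begin{proof}
The space $X_j^{j+1}(P)$ is the realization of the semi-cubical space $a\mapsto X_j^j(P\sqcup A_{j+1}^{\sqcup a})$. It suffices to show that all its face maps are equivalences. As $P$ is arbitrary, we need only treat the two maps $X_j^j(P\sqcup A_{j+1})\to X_j^j(P)$.

Choose points $x_t\in S^j$, $t\in\NN$, with disjoint disc neighborhoods, and put $D_t=\{x_t\}\times D^{n-j-1}\subseteq A_{j+1}$. Define $Z_T$ like $X_j^j(P\sqcup A_{j+1})$, but with each manifold $W$ equipped with an element of $\CE(D_T;W)$. Proposition~\ref{discs}(1) and Lemma~\ref{hyper}(1), applied in each cubical degree, give
\[
\hocolim_{T\ne\emptyset}Z_T\simeq X_j^j(P\sqcup A_{j+1}).
\]

Let $R_T\subseteq A_{j+1}$ be the complement of the tubular neighborhoods of the $D_t$, $t\in T$. For $T\ne\emptyset$ it has handles of index $<j$. Cutting along the embedded $D_T\times I$ gives an equivalence $Z_T\simeq X_j^j(P\sqcup R_T)$. Indeed, the normal framing and the structure on the removed part extend from $D_T$ in a contractible space of ways. Moreover, by Lemma~\ref{straight}(3), the cut manifold lies in $\cM_j$ if and only if the original one does.

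Under this equivalence, the two maps $Z_T\to X_j^j(P)$ glue in a copy of $D^n$ or of $S^j\times D^{n-j}$ along a copy of $R_T$ in its boundary. Both are equivalences by (F1) and Lemma~\ref{glue}. The poset of nonempty finite subsets of $\NN$ is contractible, so the two maps from the homotopy colimit are equivalences as well.
\end{proof}

\subsection{Independence of the dimension}

\begin{proof}[Proof of Theorem~\ref{const}]
The unit disc bundle of $\xi$ is a family of endomorphisms of $\emptyset$ in $\cC_\xi$. The resulting infinite loop map
\[
\Omega^\infty\Sigma^\infty B_+\to\Omega|\cC_\xi|
\]
is an equivalence. This is Genauer's theorem~\cite[Theorem~4.5]{Ge}, in the form used in~\cite[Section~4]{RS}. The functor $-\otimes\RR$ is symmetric monoidal and sends the disc bundle of $\xi$ to that of $\xi\oplus\RR$. Both classifying spaces are connected, since every object has a morphism to $\emptyset$. Hence $|\cC_\xi|\to|\cC_{\xi\oplus\RR}|$ is an equivalence.

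We have $\cM_n=\cM$, so $X_n^n$ is a presheaf on $\cC_\xi$. For any union $A$ of marks, the presheaf $\cM(-\sqcup A)$ is represented by the dual of $A$, and so its colimit is contractible. The colimit of $X_n^n$ is therefore $L^{n+1}$, with one factor for each index. By Lemma~\ref{glue} with $j=n$, the presheaf $X_n^n$ sends all morphisms to equivalences. Thus there is a fiber sequence
\[
X_n^n(P)\to L^{n+1}\to|\cC_\xi|.
\]
It maps to the corresponding sequence for $\xi\oplus\RR$, by the inclusion $L^{n+1}\to L^{n+2}$ in the middle. Since the map of bases is an equivalence, $X_n^n(P)$ is the fiber of the map $X_{n+1}^{n+1}(P\otimes\RR)\to L$ which records the marks of index $n+1$. By Propositions~\ref{stepone} and~\ref{steptwo}, this fiber is $X_n^n(P\otimes\RR)$. So stabilization is an equivalence on $X_n^n$.

Suppose that stabilization is an equivalence on $X_{j+1}^{j+1}$, where $3\le j<n$. Then it is one on $X_j^{j+1}$ by Proposition~\ref{stepone}. Passing to fibers over $L$, it is one on $X_j^j$ by Proposition~\ref{steptwo}. By downward induction we reach $X_3^3$. A last application of Proposition~\ref{stepone} gives the assertion for $X_2^3$.
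\end{proof}

\end{document}
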